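\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ot}{\otimes}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\rs}{\mathrm{s}}
\newcommand{\rn}{\mathrm{n}}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Mirror Theorem for Calabi-Yau Manifolds with a Reflection]{Mirror Theorem for Calabi-Yau Manifolds\\ with a Reflection}
\author{Claude}
\date{Autonomous unpublished manuscript}

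\begin{abstract}
We prove a mirror theorem in genus zero and one for every projective Calabi-Yau manifold with an involution fixing a divisor $R$. After a mirror map, the invariant part of the quantum connection is rational in the direction of $R$. The elliptic potential is given by a closed formula of BCOV type, up to a term with rational derivative in that direction. This derivative vanishes if the quotient orbifold satisfies the genus one Virasoro constraint. No ambient space and no positivity of $R$ are assumed, so the theorem applies to all Borcea-Voisin threefolds and to rigid double octics.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected smooth complex projective variety of dimension $n\ge 1$ with trivial canonical bundle. A {\em reflection} of $X$ is an involution $\iota$ whose fixed locus $X^\iota$ has a component of codimension one. Fix a reflection, and let
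\[ R\subset X^\iota \]
be any nonempty union of such components.

Examples are the smooth Calabi-Yau Weierstrass models, the Borcea-Voisin threefolds \cite{Voisin}, and the resolved double octics of \cite{CM}. Some of the latter are rigid and so have no mirror threefold. Every deformation class of Calabi-Yau complete intersections in a projective space also contains an example: take general equations that are even in one coordinate.

Let $N\subset H^2(X,\CC)$ be the span of the $\iota$-invariant divisor classes. We regard curve classes as linear forms on $N$. Let $\Gamma$ be the monoid of the forms $\frac12[C]$, where $C$ is an effective $1$-cycle. Put
\[ \Lambda:=\Big\{\sum_{\beta\in\Gamma}c_\beta q^\beta \ :\ c_\beta\in\CC\Big\},\qquad
\theta_a q^\beta:=(a\cdot\beta)q^\beta\ \ (a\in N),\qquad \theta:=\theta_R . \]
We call $R\cdot\beta$ the {\em weight} of $q^\beta$. It may have either sign. Let $\Lambda_b\subset\Lambda$ be the ring of series in which only finitely many weights occur, and let
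\[ \cO:=\{f_1/f_2\ :\ f_1,f_2\in\Lambda_b,\ f_2|_{q=0}\ne0\}\subset\Lambda . \]
The elements of $\cO$ are rational along the orbits $q^\beta\mapsto\lambda^{2R\cdot\beta}q^\beta$. If $R$ is ample, they are rational in all the variables.

We write $Q^\beta$ for the Novikov variables of $X$ and $*$ for the quantum product. A {\em mirror map} is a substitution
\[ Q^\beta=q^\beta e^{g\cdot\beta},\qquad g\in N\ot\Lambda,\quad g|_{q=0}=0 . \]
It pulls the quantum connection back to $\nabla_a:=\theta_a+z^{-1}(a+\theta_ag)*$. Choose a basis $\gamma_0=1,\gamma_1,\dots$ of $H^*(X,\CC)^\iota$ consisting of classes of pure Hodge type, and give $z$ the type $(1,1)$.

\medskip

The first main result concerns rational curves.

\begin{Thm}\label{Zero}
There are a mirror map and a basis $B_i=\gamma_i+O(q)$ of $H^*(X,\CC)^\iota\ot\Lambda[z]$, with $B_i$ of the same type as $\gamma_i$, such that
\[ z\nabla_aB_i\in\sum_l\cO[z]\,B_l\qquad\text{for all $i$ and all $a\in N$.} \]
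Write $B_0=I_0\cdot1$. Then the Yukawa couplings
\[ I_0^2\int_X(a_1+\theta_{a_1}g)*\cdots*(a_n+\theta_{a_n}g),\qquad a_1,\dots,a_n\in N, \]
belong to $\cO$.
\end{Thm}

Let $G_p$ be the superdeterminant of the matrix expressing the $B_i|_{z=0}$ of type $(p,\cdot)$ through the $\gamma_i$. In \S\ref{det} we define series
\[ D_p\in G_p\cdot\cO^\times\quad(0\le p\le n),\qquad \Delta\in\cO^\times \]
by explicit formulas in the genus zero invariants of the orbifold $\cX:=[X/\iota]$. Let $d$ be the dimension of the Chen-Ruan cohomology of $\cX$, and let
\[ \lan\;\ran_{1,0}:=\sum_{\beta\ne0}N_\beta Q^\beta,\qquad N_\beta:=\deg[\overline M_{1,0}(X,\beta)]^{\mathrm{vir}} . \]
The second main result expresses these elliptic invariants of $X$.

\begin{Thm}\label{Main}
Under the mirror map constructed for Theorem \ref{Zero},
\begin{multline}\label{formula}
\lan\;\ran_{1,0}=\frac{\chi_{\mathrm{top}}(X)}{24}\log I_0+\frac1{24}\int_Xg\,c_{n-1}(TX)\\
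+\frac12\sum_{p=0}^n\Big(p-\frac n2\Big)\log D_p+\frac{(n+1)(3n+2)}{48}\log\Delta+\Phi ,
\end{multline}
where $\theta\Phi\in\cO$. More precisely:
\begin{enumerate}
\item $\theta\Phi=P_+/\Delta_++P_-/\Delta_-$, where only the weights $\pm1,\dots,\pm d$ occur in $P_\pm$ and in $\Delta_\pm-1$. The series $\Delta_\pm$ are determined by the genus zero invariants of $\cX$.
\item If $\cX$ satisfies the genus one Virasoro constraint $L_1$, then $\theta\Phi=0$.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{Finite}
All the $N_\beta$ are determined by the genus zero invariants of $\cX$ and the $N_\beta$ with $|R\cdot\beta|\le d$.
\end{Cor}

For threefolds we obtain the expression predicted by Bershadsky, Cecotti, Ooguri, and Vafa \cite{BCOV}. The derivative of its holomorphic ambiguity along $R$ is rational.

\begin{Cor}\label{Three}
Let $n=3$, $h^{1,0}(X)=0$, and $\rho=\dim N$. Then
\[ \theta\left(\lan\;\ran_{1,0}-\frac1{24}\int_Xg\,c_2(TX)
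+\frac12\log\Big(I_0^{\,3+\rho-\chi_{\mathrm{top}}(X)/12}\det\frac{\partial\log Q}{\partial\log q}\Big)\right)\in\cO . \]
\end{Cor}

\medskip

For complete intersections in projective spaces, the genus zero theorem is due to Givental \cite{Gequiv} and Lian, Liu, and Yau \cite{LLY}. The elliptic formula is due to Zinger \cite{Zinger} and Popa \cite{Popa}. Kim and Lho \cite{KL} derived it from quasimaps, and Eriksson, Freixas i Montplet, and Mourougane \cite{EFM} matched it with analytic torsion for hypersurfaces. We check in \S\ref{compare} that \eqref{formula} has exactly the coefficients of that formula. These computations of invariants need an ambient space in which $X$ is cut out by positive bundles. The same is true of the higher genus results of \cite{CGL} and of the genus zero results of \cite{Schaug} on some Borcea-Voisin orbifolds. Here the reflection takes the place of the ambient space.

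Closest in method are the papers of Satake and Takahashi \cite{ST} and of Shen and Zhou \cite{SZ}, who obtain modular forms from the WDVV equations of quotients of elliptic curves. Quotients of Fermat hypersurfaces are treated in \cite{IMRS}. Those papers concern the invariants of the quotient, while Theorem \ref{Main} concerns those of $X$.

The results have three limits. We construct a rational connection, but no mirror family of varieties. We say nothing about the $N_\beta$ with $R\cdot\beta=0$. Finally, we do not prove $\theta\Phi=0$ in general. The hypothesis of Theorem \ref{Main}(2) holds if the big quantum cohomology of $\cX$ is generically semisimple \cite{DZ}, and it is conjectured for all orbifolds \cite{JT}. A proof for manifolds has been announced in \cite{LiuWang}; we do not use it.

\medskip

The proof has two steps. The first, in \S\ref{orbifold}, is geometric. The twisted sector of $R$ provides a class of degree $\frac12$ whose square is $R$. Hence a first derivative along $R$ can be traded for a second derivative along this class, in which the quantum product is polynomial. The difference of the two derivatives is a diagonalizable operator, and its eigenvectors form the rational frame. A relation among divisors on the moduli space of bielliptic curves then separates the elliptic invariants of $X$ from those of $\cX$. The second step, in \S\ref{explicit}, is algebraic. We identify certain traces with logarithmic derivatives of determinants, and we control the remainder by identities of Liu \cite{Liu}.

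Generating directions in cohomology by higher order operators is an idea familiar from \cite{BigI,Grec}. The vector field that we use is a combination of quantum powers of the Euler field, whose brackets were computed in \cite{HM}.

\section{Orbifold Elliptic Expression}\label{orbifold}

Since $\iota$ fixes a divisor, it acts by $-1$ on the holomorphic volume form. Hence every component of $X^\iota$ has odd codimension. The Chen-Ruan cohomology of $\cX$ is
\[ H=H^+\oplus H^-,\qquad H^+:=H^*(X,\CC)^\iota,\qquad H^-:=H^*(X^\iota,\CC). \]
Its pairing $(\ ,\ )$ is $\frac12\int_X$ on $H^+$ and $\frac12\int_{X^\iota}$ on $H^-$. A class of Hodge type $(p,p')$ on a component of codimension $e$ is given the type $(p+\frac e2,p'+\frac e2)$ and the parity $p+p'$. By the {\em degree} we mean the first entry of the type. Let $H_j$ be the part of degree $j$. It lies in $H^+$ if $j\in\ZZ$ and in $H^-$ otherwise. Define operators $\mu$ and $\epsilon$ by
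\[ \mu|_{H_j}=j-\tfrac n2,\qquad \epsilon|_{H^\pm}=\pm1 . \]

The Gromov-Witten classes of $\cX$ form a cohomological field theory on $H$ \cite{AGV}; we use the normalization of \cite{Tseng}. Write $\lan\cdots\ran_0$ and $\lan\cdots\ran_1$ for the primary invariants of $\cX$ in genus zero and one, summed over $\beta\in\Gamma$ with the factor $Q^\beta$. The virtual classes are algebraic and $c_1(\cX)=0$. So $\lan h_1,\dots,h_m\ran_0$ vanishes unless $\sum(\deg h_i-1)=n-3$, and $\lan h_1,\dots,h_m\ran_1$ vanishes unless $\sum(\deg h_i-1)=0$. The same holds for the second entry of the type.

A stable map to $\cX$ is an equivariant map from a double cover of the domain to $X$. The number of twisted markings is even. In genus zero the cover is trivial if there are none. Hence the small quantum product of $\cX$ restricts on $H^+$ to that of $X$.

\subsection{Genus zero theory}

Let $\phi_1,\dots,\phi_k\in H^-$ be the units of the divisorial components of $X^\iota$. They form a basis of the classes of type $(\frac12,\frac12)$. Let $\phi$ be the sum of those belonging to $R$. Put
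\[ A:=\CC[[Q^\beta:\beta\in\Gamma]][[u,v_1,\dots,v_k]],\qquad v:=\phi+\sum v_i\phi_i , \]
and let $\fm$ be the maximal ideal of $A$. Let $t$ be a variable of type $(\frac12,\frac12)$, and give the elements of $A$ the type $(0,0)$. From now on $*$ is the quantum product of $\cX$ at the point
\[ \tau:=\log Q+t\,v+t^2u\cdot 1 , \]
that is,
\[ (h_1*h_2,h_3)=\sum_{m\ge0}\frac{t^m}{m!}\lan h_1,h_2,h_3,\underbrace{v,\dots,v}_m\ran_0 . \]
The product is homogeneous, so it is polynomial in $t$.

Call a continuous derivation $\xi$ of $A$ {\em logarithmic} if $\xi Q^\beta=((\xi\log Q)\cdot\beta)Q^\beta$ for some $\xi\log Q\in N\ot A$. Such a derivation is determined by $\xi\tau$. The operators
\[ \nabla_\xi:=\xi+z^{-1}(\xi\tau)* \]
satisfy $[\nabla_\xi,\nabla_{\xi'}]=\nabla_{[\xi,\xi']}$. They also commute with
\[ \partial:=z\frac{\partial}{\partial t}+M,\qquad\text{where}\quad V:=\frac{\partial\tau}{\partial t}=v+2tu,\quad M:=V*\ . \]

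\begin{Lemma}\label{classical}
Let $i:R\to X$ be the inclusion. Modulo $\fm$ we have
\[ M\gamma=i^*\gamma\quad(\gamma\in H^+),\qquad M\delta=i_*\delta-\tfrac t2\,\delta\quad(\delta\in H^*(R)\subset H^-), \]
and $M=0$ on the cohomology of the other components of $X^\iota$.
\end{Lemma}

\begin{proof}
A map of degree zero with a marking at $\phi$ is constant with value in $R$. Suppose that it has $2l$ twisted and $m$ untwisted markings. The moduli space is $R\times\mathcal H$, where $\mathcal H$ is a space of double covers of dimension $2l+m-3$. The obstruction bundle is $N_{R/X}\boxtimes\mathbb E^\vee$, where the Hodge bundle $\mathbb E$ of the cover has rank $l-1$. All insertions come from $R$, so the invariant vanishes unless $2l+m-3\le l-1$. This leaves $(l,m)=(1,1)$, where $\deg\mathcal H=\frac12$, and $(l,m)=(2,0)$, where $\int_{\mathcal H}c_1(\mathbb E)=\frac14$.
\end{proof}

The element $V*V+\frac t2V$ has type $(1,1)$. Hence it is of the form $w+tv'+t^2u'\cdot1$, where $v'$ is a combination of the $\phi_i$ and
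\[ w=(v*v)|_{t=0} . \]
The coefficients of $w$ are algebraic classes in $H^+$, so $w\in N\ot A$. Therefore there is a unique logarithmic derivation $\theta$ of $A$ with
\begin{equation}\label{theta} \theta\tau=V*V+\tfrac t2V . \end{equation}
It will become the derivation $\theta$ of the introduction. By Lemma \ref{classical},
\begin{equation}\label{thetaR} \theta\tau\equiv R \mod \fm . \end{equation}
In particular $\theta\fm\subset\fm$.

\subsection{A second order operator}

Put $\partial':=\partial+\frac t2$ and
\[ \sL:=\nabla_\theta-z^{-1}\partial'\partial . \]
By \eqref{theta} the terms with $z^{-1}$ cancel:
\begin{equation}\label{L}
\sL=\theta-z\frac{\partial^2}{\partial t^2}-\Big(2M+\frac t2\Big)\frac{\partial}{\partial t}-\frac{\partial M}{\partial t} .
\end{equation}
Thus $\sL$ acts on $\cM:=H\ot A[t,z]$ and preserves types. The part $\cM_j$ of degree $j$ is a free $A$-module of finite rank. Since $[\partial,\partial']=z/2$, we have
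\begin{equation}\label{comm}
[\sL,\partial]=\tfrac12\partial,\qquad[\sL,\partial']=-\tfrac12\partial',\qquad[\sL,z]=0,\qquad[\sL,\nabla_\xi]=\nabla_{[\theta,\xi]} .
\end{equation}
Note also that $t=2(\partial'-\partial)$.

\begin{Prop}\label{linear}
There are $g\in N\ot\fm$ and eigenvectors $y_0,\dots,y_k\in\fm$ of $\theta$ such that the elements $q^\beta:=Q^\beta e^{-g\cdot\beta}$ satisfy
\[ \theta q^\beta=(R\cdot\beta)q^\beta,\qquad A=\Lambda[[y_0,\dots,y_k]] . \]
Moreover, every eigenvector of $\sL$ in $\cM_j/\fm\cM_j$ lifts to an eigenvector in $\cM_j$, and $\cM_j$ has a basis of eigenvectors of pure type.
\end{Prop}

\begin{proof}
Choose an ample class $a_0\in N$ which is integral on $\Gamma$. Give $Q^\beta$ the order $a_0\cdot\beta$, and give $u$ and the $v_i$ the order $1$. Let $F^m\subset A$ be the ideal of series of order at least $m$. It is preserved by $\theta$. The Jordan decompositions on the finite dimensional spaces $A/F^m$ and $\cM_j/F^m\cM_j$ give in the limit
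\[ \theta=\theta_\rs+\theta_\rn,\qquad \sL=\sL_\rs+\sL_\rn . \]
Here $\theta_\rs$ and $\theta_\rn$ are derivations, and $\sL_\rn(fh)=\theta_\rn(f)h+f\sL_\rn h$ for $f\in A$. We will show that both nilpotent parts vanish.

By \eqref{comm}, $\sL_\rn$ commutes with $\partial$, $\partial'$, and $z$, and hence with $t$. By Lemma \ref{classical} and \eqref{L}, modulo $\fm$ the operator $\sL$ acts by $\frac12$ on $H^*(R)$ and by $0$ on the other summands of $H$. These eigenvectors generate $\cM/\fm\cM$ under $\partial$, $\partial'$, and $z$. Hence
\begin{equation}\label{Ln} \sL_\rn\equiv0\mod\fm . \end{equation}

Next we diagonalize $\theta_\rs$. The operator $\theta$ is invertible on the image of $\theta_\rs$. So by \eqref{thetaR} there is $g\in N\ot\fm$ such that $\theta_\rs$ kills $\theta\log Q-R-\theta g$. Then $q^\beta$ is a generalized eigenvector of $\theta$ in every $A/F^m$, and $\theta_\rs q^\beta=(R\cdot\beta)q^\beta$. The quotient of $\fm$ by $\fm^2$ and the $Q^\beta$, $\beta\ne0$, has the basis $u,v_1,\dots,v_k$. Choose eigenvectors $y_0,\dots,y_k\in\fm$ of $\theta_\rs$ that map to a basis of it. Then $A=\Lambda[[y_0,\dots,y_k]]$. It follows that $\theta_\rs$ and $\theta_\rn$ are logarithmic and that $\theta_\rn\tau\equiv0$ modulo $\fm$.

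Let $\xi$ be the derivation with $\xi q^\beta=(a_0\cdot\beta)q^\beta$ and $\xi y_i=y_i$. It commutes with $\theta_\rs$ and acts by $m$ on $F^m/F^{m+1}$. The derivations $(\ad\theta)^l\xi=(\ad\theta_\rn)^l\xi$ tend to zero as $l\to\infty$. By \eqref{comm}, so do the operators $(\ad\sL)^l(z\nabla_\xi)$. Therefore $\nabla_\xi$ commutes with $\sL_\rs$, and
\[ [\sL_\rn,\nabla_\xi]=[\sL,\nabla_\xi]=\nabla_{[\theta_\rn,\xi]}=[\nabla_{\theta_\rn},\nabla_\xi] . \]

The difference $Z:=\sL_\rn-\nabla_{\theta_\rn}$ is thus a matrix over $A[t,z^{\pm1}]$ that commutes with $\nabla_\xi$. By \eqref{Ln} it vanishes modulo $F^1=\fm$. Suppose that it vanishes modulo $F^m$ for some $m\ge1$. By the divisor equation, $(\xi\tau)*$ is the cup product with $a_0$ modulo $\fm$. Hence
\[ mZ+z^{-1}[a_0\cup,Z]\equiv0\mod F^{m+1} . \]
Since $a_0\cup$ is nilpotent, $Z$ vanishes modulo $F^{m+1}$. Thus $Z=0$.

Applying $Z$ to the unit gives $z^{-1}\theta_\rn\tau=\sL_\rn1\in\cM$. This forces $\theta_\rn\tau=0$. Hence $\theta_\rn=0$, and then $\sL_\rn=0$. Eigenvectors lift by projection to the eigenspaces of $\sL=\sL_\rs$, and the lift of a basis is a basis.
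\end{proof}

\subsection{The rational frame}\label{frame}

The ideal $(y_0,\dots,y_k)$ is stable under $\theta$, and the quotient of $A$ by it is $\Lambda$. {\em From now on we pass to this quotient} and keep the same notation. So $g$, $u$, and $v$ are series in $q$, the element $g$ defines a mirror map, $\theta=\theta_R$, and $\cM=H\ot\Lambda[t,z]$. All these data are constructed from the genus zero invariants of $\cX$.

Let $\cM_b\subset\cM$ be the span of the eigenvectors of $\sL$. The coefficients of an eigenvector with respect to an eigenbasis have pure weight. Hence an eigenbasis of $\cM_j$ is a $\Lambda_b$-basis of $\cM_b\cap\cM_j$. By \eqref{comm}, $\cM_b$ is stable under $z$, $\partial$, and $\partial'$, and so under $t$. Since $[\theta,\theta_a]=0$, it is also stable under every $z\nabla_{\theta_a}$.

Extend $\{\gamma_i\}$ to a basis of $H$ by classes of pure type on the components of $X^\iota$. Each $\gamma_i$ is an eigenvector of $\sL$ at $q=0$. Lift it to an eigenvector $e_i\in\cM$ of the same type.

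\begin{Prop}\label{rational}
The elements $t^lz^me_i$ of degree $j$ form a basis of $\cM_j$ that differs from any eigenbasis by an invertible matrix over $\cO$. Consequently
\[ z\nabla_{\theta_a}e_i\in\sum_{i'}\cO[t,z]\,e_{i'} . \]
\end{Prop}

\begin{proof}
These elements lie in $\cM_b$, so the matrix expressing them through an eigenbasis has entries in $\Lambda_b$. It is invertible at $q=0$, and hence over $\cO$. The last claim follows because $z\nabla_{\theta_a}e_i\in\cM_b$.
\end{proof}

For $\gamma_i\in H^+$ put $B_i:=e_i|_{t=0}$. It has integral degree, so it lies in $H^+\ot\Lambda[z]$. Setting $t=0$ in Proposition \ref{rational} proves the first assertion of Theorem \ref{Zero}. Since $M\cdot1=v+2tu$, the equation $\sL e_0=0$ for $e_0=I_0\cdot1$ reads
\begin{equation}\label{I0} \theta\log I_0=2u . \end{equation}

\subsection{Genus one theory}

Define a type preserving endomorphism $\cT$ of $H\ot\Lambda$ by
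\[ (\cT h_1,h_2):=\lan v,v,h_1,h_2\ran_0 . \]
If $M=M_0+tM_1+\cdots$, then
\begin{equation}\label{M1} M_1=\cT+2u . \end{equation}
Let
\[ F_1:=-\frac1{24}\int_X(\log Q)\,c_{n-1}(TX)+\lan\;\ran_{1,0} \]
be the elliptic potential of $X$. Since $\theta\log Q=w$, the derivative $\theta F_1$ is the one-pointed elliptic invariant of $X$ with insertion $w$. The invariant $\lan w\ran_1$ of $\cX$ also counts maps whose double cover is nontrivial. The next result removes them.

\begin{Prop}\label{bielliptic}
We have $\displaystyle \theta F_1=\frac12\lan w\ran_1-\frac1{16}\Str(\epsilon\cT)$.
\end{Prop}

\begin{proof}
Let $\mathcal B$ be the stack of genus one twisted stable maps to $B\ZZ_2$ with two markings, both twisted. It is smooth, and it is proper and quasi-finite over $\overline M_{1,2}$ \cite{ACV}. The divisor of $\overline M_{1,2}$ where the markings collide pulls back to $\delta_0+\delta_1$, where the cover of the genus one part is trivial on $\delta_0$ and nontrivial on $\delta_1$. The divisor $\delta_{\mathrm{irr}}$ is locally defined by the product of the smoothing parameters of the nonseparating nodes. Sorting these nodes by their monodromy, we write its pullback as $\delta_++\delta_-$, where $\delta_+$ corresponds to untwisted nodes. We claim that
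\begin{equation}\label{relation} 12\,\delta_0-4\,\delta_1+\delta_+-\delta_-=0\quad\text{in }\mathrm{Pic}(\mathcal B)\ot\mathbb Q . \end{equation}

A point in the interior of $\mathcal B$ is a smooth curve $(C,b_1,b_2)$ with a square root of the line bundle of $b_1+b_2$. This root is the line bundle of a unique point $c\in C$. With $b_1$ as the origin we have $b_2=2c\ne0$. In a Weierstrass model $y^2=4x^3-g_2x-g_3$, the quantity
\[ f:=\frac{y(c)^4}{g_2^3-27g_3^2} \]
does not depend on the model. It is a unit on the interior of $\mathcal B$.

Near a general point of $\delta_0$ or $\delta_1$, a local equation is given by $2c=0$. On $\delta_0$ the point $c$ is the origin, so $f$ has a pole of order $12$. On $\delta_1$ it is a nonzero $2$-torsion point, so $f$ has a zero of order $4$.

Near a general point of $\delta_{\mathrm{irr}}$ write $C=\CC^*/\kappa^\ZZ$ and $b_2=s$, where $\kappa$ is the smoothing parameter. The discriminant has a simple zero in $\kappa$, and up to a constant factor
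\[ y(c)=\sum_{m\in\ZZ}\frac{\kappa^mc\,(1+\kappa^mc)}{(1-\kappa^mc)^3} . \]
If $c=\pm\sqrt s$, the node is untwisted and $f$ is $\kappa^{-1}$ times a unit. If $c=\pm\sqrt{\kappa s}$, the node is twisted and $y(c)=c-\kappa/c+O(\kappa)$, so $f$ is $\kappa$ times a unit. This proves \eqref{relation}.

Composing with $\cX\to B\ZZ_2$ and stabilizing maps the moduli spaces of genus one stable maps with two twisted markings to $\mathcal B$. Stabilization does not affect the distinctions made above: unmarked rational tails carry trivial covers, and the monodromy is constant along a contracted chain. We integrate \eqref{relation} against the virtual classes, with $v$ inserted at both markings, and apply the splitting axiom to each open and closed part of the glued moduli spaces.

The divisor $\delta_\pm$ gives $\frac12\Str(\cT|H^\pm)$, and $\delta_0+\delta_1$ gives $\lan w\ran_1$. The one-pointed genus one maps with trivial cover form the stack $[\overline M_{1,1}(X,\beta)/\iota]$, so $\delta_0$ gives $\frac12\theta F_1$. Therefore
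\[ 8\,\theta F_1-4\lan w\ran_1+\tfrac12\Str(\epsilon\cT)=0 . \qedhere \]
\end{proof}

\section{Explicit Computations}\label{explicit}

In this section we finish the proof of Theorem \ref{Zero} and integrate the expression in Proposition \ref{bielliptic}.

\subsection{Determinants}\label{det}

For $j\in\frac12\ZZ$ put
\[ T_j:=\Str(M_1|H_j)-\Str(M_1|H_j)\big|_{q=0} . \]
Let $G_j$ be the superdeterminant of the matrix expressing the $e_i|_{t=z=0}$ of degree $j$ through the $\gamma_i$. For integral $j$ this agrees with the introduction. Outside $0\le j\le n$ we have $T_j=0$ and $G_j=1$.

\begin{Lemma}\label{D}
There is a unique series $D_j=1+O(q)$ such that $\log D_j$ has no terms of weight zero and
\begin{equation}\label{Dj} \theta\log D_j=T_j+2\sum_{i<j}T_i , \end{equation}
the sum being over $i\in\frac12\ZZ$. It lies in $G_j\cdot\cO^\times$.
\end{Lemma}

\begin{proof}
Let $\mathsf W$ be the matrix expressing an eigenbasis of $\cM_j$ through its value at $q=0$, and let $W_j$ be its superdeterminant. In the latter basis write $\sL=\theta+K$. Then $\theta\mathsf W+K\mathsf W=\mathsf W\,(K|_{q=0})$, so
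\[ \theta\log W_j=\Str K|_{q=0}-\Str K . \]
By \eqref{L}, the diagonal block of $K$ on $t^lz^mH_{j-l/2-m}$ is $-(2l+1)M_1-\frac l2$. Hence
\[ \theta\log W_j=\sum_{l,m\ge0}(2l+1)\,T_{j-l/2-m} . \]
On the other hand, the basis $t^lz^me_i$ is block triangular with respect to the powers of $t$ and $z$. Proposition \ref{rational} therefore gives
\[ W_j\in\cO^\times\cdot\prod_{l,m\ge0}G_{j-l/2-m} . \]
Now use the identities
\[ (1-x)(1-x^2)\sum_{l,m}x^{l+2m}=1,\qquad(1-x)(1-x^2)\sum_{l,m}(2l+1)x^{l+2m}=\frac{1+x}{1-x} , \]
where $x$ stands for the shift of $j$ by $-\frac12$. They show that
\[ \frac{W_j\,W_{j-3/2}}{W_{j-1/2}\,W_{j-1}} \]
lies in $G_j\cdot\cO^\times$ and satisfies \eqref{Dj}. Dividing by a unit of weight zero, which lies in $\cO^\times$, gives $D_j$. Uniqueness is clear.
\end{proof}

Define $\Delta:=D_{n+1}^{-1}$. Then $\Delta\in\cO^\times$ and
\begin{equation}\label{Delta} \theta\log\Delta=-2\sum_jT_j . \end{equation}
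Since $M_1$ is self-adjoint, $T_j=T_{n-j}$. So \eqref{Dj} gives
\begin{equation}\label{dual} D_j\,D_{n-j}=\Delta^{-1} . \end{equation}

\subsection{Proof of Theorem \ref{Zero}}

Only the Yukawa couplings remain. All our operators preserve the summand of $\cM$ spanned by the types $(j,j)$, so \S\ref{det} applies to this summand alone. Its classes of degree $0$ and $n$ are the multiples of $1$ and of the point class. If $B_{\mathrm{top}}$ is the basis element of type $(n,n)$, then Lemma \ref{D} and \eqref{dual} give $I_0\int_XB_{\mathrm{top}}|_{z=0}\in\cO$. By the first assertion of the theorem at $z=0$, the class
\[ (a_1+\theta_{a_1}g)*\cdots*(a_n+\theta_{a_n}g)*B_0 \]
lies in $\cO\cdot B_{\mathrm{top}}|_{z=0}$. We multiply it by $I_0$ and integrate over $X$. \qed

\subsection{Trace terms}

Write $\chi:=\chi_{\mathrm{top}}(X)$ and $\chi':=\chi_{\mathrm{top}}(X^\iota)$. The Lefschetz fixed point formula gives the following supertraces on $H$:
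\begin{equation}\label{euler} \Str1=\frac{\chi+3\chi'}2,\qquad\Str\epsilon=\frac{\chi-\chi'}2 . \end{equation}
We also need the identity of Libgober and Wood \cite{LW} for $\cX$.

\begin{Lemma}\label{LibWood}
On $H$ we have $\Str\mu^2=\frac n{12}\Str1$.
\end{Lemma}

\begin{proof}
By the holomorphic Lefschetz formula, the supertrace of $\iota^*e^{s\mu}$ on $H^*(X)$ is
\[ \sum_Y\int_Y\prod_x\frac{x\sinh((x-s)/2)}{\sinh(x/2)}\prod_\nu\frac{\cosh((\nu-s)/2)}{\cosh(\nu/2)} . \]
Here $Y$ runs over the components of $X^\iota$, and $x$ and $\nu$ run over the Chern roots of $TY$ and $N_{Y/X}$. Modulo $s^3$ the two factors are
\[ x\Big(1+\frac{s^2}8\Big)-s\Big(1+\frac{x^2}{12}+\cdots\Big),\qquad 1+\frac{s^2}8-s\Big(\frac\nu4+\cdots\Big) . \]
Without the second product, the same expression is the supertrace of $e^{s\mu}$ on $H^-$.

Put $m=\dim Y$ and $\kappa_Y=\int_Yc_1(TY)c_{m-1}(TY)$, and note that $c_1(N_{Y/X})=-c_1(TY)$. The coefficients of $s^2$ give
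\begin{align*}
\Str(\mu^2|H^-)&=\sum_Y\Big(\frac m{12}\chi_{\mathrm{top}}(Y)+\frac{\kappa_Y}6\Big),\\
\Str(\iota^*\mu^2|H^*(X))&=\sum_Y\Big(\Big(\frac m{12}+\frac{n-m}4\Big)\chi_{\mathrm{top}}(Y)-\frac{\kappa_Y}3\Big).
\end{align*}
In the same way $\Str(\mu^2|H^*(X))=n\chi/12$. The first supertrace plus half of the other two is $n\chi/24+n\chi'/8$, as required.
\end{proof}

Consider the Frobenius supermanifold of $\cX$, with Euler field $E$ and primary genus one potential $\cG$. Let $E^m$ be the $m$-th quantum power of $E$. Double brackets denote derivatives of the genus zero potential, and $\sum h_\alpha\ot h^\alpha$ is the diagonal of $H$. Put
\begin{equation}\label{Psi}
\Psi:=E^2\cG+\frac1{24}\sum_\alpha\lan\!\lan E,E,h_\alpha,h^\alpha\ran\!\ran_0-\frac12\Str\Big(\Big(\frac n{12}-\mu^2\Big)\,E*\Big) .
\end{equation}
On the small phase space, the genus one constraint $L_1$ is the equation $\Psi=0$ (see \cite[(2)]{Liu}).

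Consider the locus where all flat coordinates vanish except those of $1$, of the $\phi_i$, and of $N$. On it homogeneous functions are polynomial in the coordinates of $1$ and the $\phi_i$. So they can be evaluated at $\tau|_{t=1}$, which we do without change of notation. There $E=u+\frac12v=\frac12V$. By \eqref{theta}, both $E$ and $E^2$ are tangent to the locus, and
\begin{equation}\label{thetaE} \theta=4E^2+E . \end{equation}

\begin{Prop}\label{trace}
Up to an additive constant, $\theta F_1-2\Psi$ equals
\[ \theta\left(\frac\chi{24}\log I_0+\frac12\sum_{p=0}^n\Big(p-\frac n2\Big)\log D_p+\frac{(n+1)(3n+2)}{48}\log\Delta\right) . \]
\end{Prop}

\begin{proof}
For degree reasons, $\cG$ depends only on $Q$ along the locus. So $4E^2\cG=\lan w\ran_1$. Again for degree reasons, the sum in \eqref{Psi} is $\frac14\Str\cT$, and the degree preserving part of $E*$ is $u+\frac12\cT$. The term with $u$ drops out by Lemma \ref{LibWood}. Thus
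\[ \frac12\lan w\ran_1=2\Psi-\frac1{48}\Str\cT+\frac12\Str\Big(\Big(\frac n{12}-\mu^2\Big)\cT\Big) . \]
Proposition \ref{bielliptic} becomes
\[ \theta F_1-2\Psi=-\Str(\Pi\,\cT),\qquad\Pi:=\frac{\mu^2}2+\frac\epsilon{16}-\frac{2n-1}{48} . \]
By \eqref{euler} and Lemma \ref{LibWood},
\[ \Str\Pi=\frac{\chi+3\chi'}{96}+\frac{\chi-\chi'}{32}=\frac\chi{24} . \]
Let $\Pi_j$ be the eigenvalue of $\Pi$ on $H_j$. By \eqref{M1} and \eqref{I0},
\begin{equation}\label{almost} \theta F_1-2\Psi=\frac\chi{24}\,\theta\log I_0-\sum_j\Pi_jT_j+\text{constant} . \end{equation}

For $j\in\frac12+\ZZ$ with $-\frac12\le j\le n+\frac12$ we have
\[ \sum_{p\in\ZZ,\ j<p\le n}\Big(p-\frac n2\Big)=\frac{(n+1)^2}8-\frac12\Big(j-\frac n2\Big)^2 . \]
By \eqref{Dj} this is the coefficient of $T_j$ in $\frac12\sum_p(p-\frac n2)\,\theta\log D_p$. For integral $j$ the coefficient is the mean of the values at $j\pm\frac12$. In both cases it equals
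\[ \frac{(n+1)^2}8-\frac12\Big(j-\frac n2\Big)^2-\frac{1+(-1)^{2j}}{16}=\frac{(n+1)(3n+2)}{24}-\Pi_j . \]
Now the proposition follows from \eqref{almost} and \eqref{Delta}.
\end{proof}

\subsection{The remainder term}

We use the following result of Liu. In it, $E^m\Psi$ is the derivative of $\Psi$ along the vector field $E^m$.

\begin{Prop}\label{LiuProp}\cite[Theorems 0.1 and 0.3]{Liu}
Put $\Psi_m:=\frac m2E^{m-1}\Psi$ for $m\ge1$. Then $\Psi_1=0$, $\Psi_2=\Psi$, and
\[ E^l\Psi_m-E^m\Psi_l=(m-l)\Psi_{l+m-1}\qquad(l,m\ge1). \]
\end{Prop}

In the notation of \cite{Liu}, $\Psi_m$ is $E^mF_1^s-\phi_m$. The result is stated there for varieties, with no odd cohomology for simplicity. Its proof is a formal calculation from the WDVV, string, and homogeneity equations, Getzler's relation on $\overline M_{1,4}$ \cite{Getzler}, and the Libgober-Wood identity. The last one holds for $\cX$ by Lemma \ref{LibWood}, and the others hold in every homogeneous cohomological field theory with unit. So the calculation applies to $\cX$, with supertraces in place of traces.

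\begin{Prop}\label{remainder}
Up to terms of weight zero, $2\Psi=P_+/\Delta_++P_-/\Delta_-$ in $\Lambda$, with $P_\pm$ and $\Delta_\pm$ as in Theorem \ref{Main}(1).
\end{Prop}

\begin{proof}
The cases $l=1,2$ of Proposition \ref{LiuProp} give
\[ E(E^m\Psi)=m\,E^m\Psi,\qquad E^2(E^m\Psi)=m\,E^{m+1}\Psi\qquad(m\ge0). \]
Define a $\Lambda$-linear form $\ell$ on $\Lambda[x]$ by $\ell(x^m):=E^m\Psi$, so that $\ell(x)=\Psi$. Extend $\theta$ to $\Lambda[x]$ by $\theta x:=4x^2+x$. By \eqref{thetaE}, the form $\ell$ commutes with $\theta$.

Let $U:=\frac12M|_{t=1}$ be the operator $E*$, and let $\pi(x):=\det(x-U)$ be its ordinary characteristic polynomial, of degree $d$. By the Cayley-Hamilton theorem $\pi(E)=0$, so $\ell$ vanishes on the ideal $(\pi)$.

This ideal is stable under $\theta$. Indeed, $[\nabla_\theta,\partial]=0$ gives $\theta M=\frac{\partial}{\partial t}(M^2+\frac t2M)$. By homogeneity $\Tr M^m\in\Lambda\, t^m$. Hence $\theta\Tr U^m=m\Tr(4U^{m+1}+U^m)$. Expanding $\log\pi$ at $x=\infty$ we find
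\[ \theta\pi=\Tr(4x+4U+1)\cdot\pi . \]

By \eqref{thetaR}, the operator $4U^2+U$ is nilpotent at $q=0$. So Hensel's lemma gives
\[ \Lambda[x]/(\pi)=\Lambda_+\times\Lambda_- , \]
where $\Lambda_\pm$ is free over $\Lambda$ of some rank $d_\pm\le d$, the element $x$ is topologically nilpotent in $\Lambda_+$, and $1+4x$ is so in $\Lambda_-$. The derivation $\theta$ preserves both factors. The topologically nilpotent elements
\[ \eta_+:=\frac{4x}{1+4x}\in\Lambda_+,\qquad\eta_-:=\frac{1+4x}{4x}\in\Lambda_- \]
satisfy $\theta\eta_\pm=\pm\eta_\pm$. Let $\ell_\pm$ be the restriction of $\ell$ to $\Lambda_\pm$. Then $\ell_\pm(\eta_\pm^m)$ has weight $\pm m$. We have $4x=\eta_+/(1-\eta_+)$ in $\Lambda_+$ and $4x=-1/(1-\eta_-)$ in $\Lambda_-$. Therefore
\[ 2\Psi=\frac12\sum_{m\ge1}\ell_+(\eta_+^m)-\frac12\sum_{m\ge1}\ell_-(\eta_-^m)-\frac12\ell_-(1), \]
and the last term has weight zero.

Define
\[ \Delta_\pm:=\det(1-\eta_\pm\,|\,\Lambda_\pm),\qquad P_\pm:=\pm\frac12\,\Delta_\pm\sum_{m\ge1}\ell_\pm(\eta_\pm^m) . \]
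The trace $\Lambda_\pm\to\Lambda$ commutes with $\theta$. Hence the $m$-th coefficient of the characteristic polynomial of $\eta_\pm$ has weight $\pm m$, and $\Delta_\pm$ is the sum of these coefficients. By the Cayley-Hamilton theorem for $\eta_\pm$, the part of $P_\pm$ of weight $\pm m$ vanishes for $m>d_\pm$.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}

Define $\Phi$ by \eqref{formula}. Since $\log Q=\log q+g$, Proposition \ref{trace} says that $\theta\Phi-2\Psi$ is constant. But $\theta\Phi$ has no terms of weight zero. So (1) follows from Proposition \ref{remainder}, and $\theta\Phi=0$ if $\Psi=0$. \qed

\subsection{Proofs of the corollaries}

For Corollary \ref{Finite} we use induction on the degree of $\beta$ with respect to an ample class. By \eqref{formula}, the coefficient of $q^\beta$ in $\Phi$ differs from $N_\beta$ by genus zero data and invariants of smaller degree. If $|R\cdot\beta|>d$, then Theorem \ref{Main}(1) determines this coefficient from $\Delta_\pm$ and the coefficients of smaller degree. \qed

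\medskip

For Corollary \ref{Three}, write $f_1\sim f_2$ if $\theta(f_1-f_2)\in\cO$. By \eqref{dual} and Lemma \ref{D},
\[ \frac12\sum_{p=0}^3\Big(p-\frac32\Big)\log D_p\sim-\frac32\log G_0-\frac12\log G_1 . \]
The only invariant class of degree $0$ is the unit, so $G_0=I_0$. The invariant classes of degree $1$ are those of $N$ and of $H^{1,2}(X)^\iota$. As $a$ runs over a basis of $N$, the classes $z\nabla_aB_0|_{z=0}=I_0\,\theta_a\log Q$ differ from the $B_i|_{z=0}$ of type $(1,1)$ by an invertible matrix over $\cO$. On $H^{1,2}(X)^\iota$ the quantum product with a divisor vanishes. So $\theta$ acts on the $B_i$ of type $(1,2)$ by a matrix over $\cO$, and the logarithm of their determinant is $\sim0$. Hence
\[ \log G_1\sim\rho\log I_0+\log\det\frac{\partial\log Q}{\partial\log q}, \]
and the corollary follows from \eqref{formula}. \qed

\subsection{Comparison with complete intersections}\label{compare}

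We end with a check of the coefficients in \eqref{formula}; it is not used in the proofs. Let $X$ be a Calabi-Yau complete intersection of dimension $n$ and degrees $l_1,\dots,l_r$ in a projective space. Let $C_0=I_0,C_1,\dots$ be the series defined in \cite{KL} by the Birkhoff factorization of the $I$-function. The natural counterparts of our determinants are
\[ D_p=C_0C_1\cdots C_p,\qquad\Delta=1-q\prod_il_i^{l_i} . \]
By \cite{Popa} (see \cite[Proposition 3.2]{KL}), $C_m=C_{n+1-m}$ and $\prod_{m=0}^{n+1}C_m=\Delta^{-1}$, in agreement with \eqref{dual}. These identities give
\begin{align*}
\frac12\sum_{p=0}^n\Big(p-\frac n2\Big)\log D_p&=\frac14\sum_{m=0}^{n+1}m(n+1-m)\log C_m\\
&=-\frac12\sum_{m=0}^{n-1}\binom{n+1-m}2\log C_m-\frac{n(n+1)}8\log\Delta .
\end{align*}
With these substitutions and $\Phi=0$, the second line of \eqref{formula} becomes
\[ -\frac{3n^2+n-2}{48}\log\Big(1-q\prod_il_i^{l_i}\Big)-\frac12\sum_{m=0}^{n-1}\binom{n+1-m}2\log C_m . \]
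This is the elliptic quasimap potential of \cite[Theorem 1.1]{KL}, and the first line of \eqref{formula} is the wall-crossing term of \cite[Theorem 1.2]{KL}.

\end{document}
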